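# The Cherlin–Zilber conjecture for dense subgroups of classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a Zariski-dense subgroup of $SL_n$, $Sp_n$, or, in characteristic $\ne2$, of $SO_n$ ($n\ge5$) or $G_2$. We prove that if $G$ has finite Morley rank as an abstract group, then it is the group of points over an algebraically closed subfield. The ambient field is not assumed to be definable. This settles Poizat's problem on simple definable linear groups in characteristic zero, apart from the types $F_4,E_6,E_7,E_8$. In particular it settles the problem in $GL_n$ for all $n\le25$.

## 1. Introduction

The Cherlin–Zilber conjecture states that an infinite simple group of finite Morley rank is an algebraic group over an algebraically closed field; see [Te] for its current status. It is open even for *definably linear* groups. These are the definable subgroups of $GL_n(K)$, where $K$ is a field of finite Morley rank with arbitrary additional structure. The main known results are as follows.

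* In positive characteristic, infinite simple definably linear groups are algebraic (Poizat [Po2]).
* In characteristic zero, such a group that is not Zariski closed consists of semisimple elements [Po2]. Its Borel subgroups are abelian and conjugate (Mustafin [Mu]), and it has no involutions (Borovik–Burdges [BoB]). These results describe a possible counterexample without excluding it.
* Blossier, Martin-Pizarro and Wagner [BMW1, BMW2] showed that simple groups definable in the coloured fields obtained by Hrushovski amalgamation are algebraic. Their proof uses the particular geometry of these fields.
* Without definability of the field, Mustafin and Poizat [MP] treated subgroups of $SL_2$ and $PSL_2$.
* Frécon [Fr] proved the conjecture in Morley rank 3.

To my knowledge, dense subgroups of $SL_3$ in characteristic zero had not been treated, even definable ones. We prove the following.

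**Theorem A.** *Let $k$ be an algebraically closed field. Let $H\le GL_n(k)$ be a connected almost simple algebraic group, irreducible on $k^n$, whose Coxeter number $h$ satisfies*
$$n\le 2h-2.\tag{$*$}$$
*Let $G$ be a Zariski-dense subgroup of $H$ which has finite Morley rank as an abstract group. Then, after conjugation in $GL_n(k)$, there is an algebraically closed subfield $F\le k$ such that $H$ is defined over $F$ and $G=H(F)$.*

The hypotheses on $H$ hold for $SL_n$ and $Sp_n$, where $h=n\ge2$. In characteristic $\neq2$ they also hold for $SO_n$ with $n\ge5$, where $h=n-1$ or $n-2$ according as $n$ is odd or even, and for $G_2\le GL_7$, where $h=6$.

**Theorem B.** *Let $K$ be a field of finite Morley rank and characteristic zero, and let $G\le GL_n(K)$ be definable, with Zariski closure $\overline G$.*

1. *Suppose $G$ is infinite, simple and not Zariski closed. Then every simple algebraic quotient of $\overline G$ has type $F_4$, $E_6$, $E_7$ or $E_8$. Moreover $n\ge26$, and the Morley rank of $G$ is divisible by $13$, $19$ or $31$.*
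2. *If $G$ is connected and $n\le25$, then $G$ contains $[\overline G,\overline G]$.*

The four remaining types are not settled here, because they have no representation satisfying $(*)$. Theorem A also does not cover abstract subgroups of $PGL_n$, whose preimages in $SL_n$ are not known to have finite Morley rank. This second difficulty does not arise in Theorem B.

**Method.** We first prove a Larsen–Pink inequality that does not require Zariski-closed sets to be definable (§3). A computation at a Coxeter element then shows that, for suitable $t_i$ in a torus and generic $b\in G$, the conjugacy classes of $h$ elements $t_ib$ are independent (§4). On the other hand, $(*)$ forces a linear relation among the traces of $2h-1$ such elements. Splitting it in the middle gives an equation $x+y=z$ in which $x$ is independent of $y$ and also of $z$.

This equation prevents long sums of traces from growing in dimension. We use it once to interpret the ring generated by $G$ (§5), and again to show that $G$ has full rank (§6).

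## 2. Conventions and quoted facts

Groups and fields may carry additional structure. "Definable" means interpretable with parameters, and "dense" means Zariski dense. We write $\mathrm{rk}$ for Morley rank.

We use the basic theory in [Po1, BN]. In a group of finite Morley rank, rank is definable and additive, and definable subgroups satisfy the descending chain condition. A definable subset is *generic* if it has full rank; equivalently, finitely many translates of it cover the group. A connected group has a unique generic type. A definably simple nonabelian group is simple.

An infinite field $K$ of finite Morley rank is algebraically closed and has no proper infinite definable subring. Hence, in characteristic zero, definable subgroups of $K^m$ are $K$-subspaces.

**Fact 1** (Ziegler [Zi]). In a totally transcendental abelian group, suppose $a,b,a+b$ are pairwise independent over an algebraically closed set of parameters. Then $a$ is generic in a coset of a connected definable subgroup, and the coset is definable over that set.

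Let $H$ be a connected almost simple algebraic group of dimension $d$, rank $r$ and Coxeter number $h$. Let $\chi:H\to H/\!/H$ be the affine quotient by conjugation.

**Fact 2** ([St]; [Bo, V.6 and VI.1.11]). The variety $H/\!/H$ has dimension $r$, and the fibres of $\chi$ have dimension $d-r$. The elements whose centralizer is a maximal torus contain a dense open set. A Coxeter element has no eigenvalue $1$ on the character lattice. It has exactly $r$ orbits on the roots, each of size $h$. In particular $d=r(h+1)$.

In §§3–5, $H$ is such a group over an algebraically closed field $k$, and $G\le H$ is a dense subgroup which is a connected group of finite Morley rank. Put
$$\alpha=\mathrm{rk}(G)/d.$$
Generic subsets of $G^m$ are dense in $H^m$. Consequently, if a definable subset of $G$ contains $G\cap U$ for some nonempty open $U\subseteq H$, then it is generic, since its complement is not dense.

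## 3. A Larsen–Pink inequality without definability

The following adapts the argument of Larsen–Pink [LP] and Hrushovski–Wagner [HW].

**Proposition 3.1.** *Every nonempty definable $X\subseteq G$ satisfies $\mathrm{rk}\,X\le\alpha\dim\overline X$.*

*Proof.* Let $\beta$ be the largest value of $\mathrm{rk}\,X/\dim\overline X$ for infinite definable $X\subseteq G$. Among the sets attaining $\beta$, choose $X$ with $\delta=\dim\overline X$ maximal. If $\delta=d$, then $\beta\le\alpha$ and we are done. Suppose $\delta<d$.

By maximality of $\beta$, each definable subset of $X$ of full rank has closure of dimension $\delta$. By Noetherianity we may shrink $X$ so that all such subsets are dense in $\overline X$. Translating by an element of $G$, we may assume that an irreducible component $Z$ of $\overline X$ of dimension $\delta$ contains $1$.

There is $g\in G$ with $\dim\overline{ZgZ}>\delta$. Otherwise $Zg=\overline{ZgZ}=gZ$ for every $g\in G$. Then $Z$ would be a closed normal subgroup of $H$ with $0<\dim Z<d$.

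Put $\mu(x,y)=xgy$. Partition $X\times X$ according to the rank of the fibres of $\mu|_{X\times X}$. Some part $W$ has rank $2\,\mathrm{rk}\,X$; let $f$ be the rank of its fibres. For $x$ in a subset of $X$ of full rank, the section $W_x$ has full rank in $X$. Hence $W$ is dense in $\overline X\times\overline X$. So the closure of $Y=\mu(W)$ contains $\mu(\overline X\times\overline X)$, and has dimension $\delta'>\delta$.

The points over which $\mu:\overline X\times\overline X\to\overline Y$ has a fibre of dimension greater than $2\delta-\delta'$ form a constructible set of dimension less than $\delta'$. Some point of $Y$ lies outside this set, so $f\le\beta(2\delta-\delta')$. Thus
$$\mathrm{rk}\,Y=2\beta\delta-f\ge\beta\delta',$$
contradicting the choice of $X$. ∎

**Corollary 3.2.** *The group $G$ meets some maximal torus $T$ of $H$ in a dense subgroup, and $h+1$ divides $\mathrm{rk}\,G$. The $G$-conjugacy class of a generic element, regarded as an imaginary element, has rank at most $\alpha r$.*

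*Proof.* Let $g\in G$ be such that $T=C_H(g)$ is a maximal torus. Proposition 3.1 gives $\mathrm{rk}\,C_G(g)\le\alpha r$ and $\mathrm{rk}\,g^G\le\alpha(d-r)$. These ranks add up to $\alpha d$, so both inequalities are equalities. By Proposition 3.1 again, $C_G(g)$ is dense in $T$. Also $\mathrm{rk}\,G=(h+1)\,\mathrm{rk}\,C_G(g)$.

The definable condition $\mathrm{rk}\,g^G=\alpha(d-r)$ holds on the intersection of $G$ with a dense open set, so it holds generically. Additivity gives the last assertion. ∎

## 4. Independent conjugacy classes

**Proposition 4.1.** *Let $T$ be a maximal torus of $H$. For $(t_1,\dots,t_h)$ in a dense open subset of $T^h$, the morphism*
$$H\to(H/\!/H)^h,\qquad b\mapsto(\chi(t_1b),\dots,\chi(t_hb))$$
*is dominant.*

*Proof.* Let $\nu\in N_H(T)$ represent a Coxeter element, and let $C$ be its conjugacy class. Write
$$\mathfrak h=\mathfrak t\oplus\bigoplus_O\mathfrak h_O,$$
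where $O$ runs over the $r$ orbits of $\nu$ on the roots, and $\mathfrak h_O$ is the sum of the $h$ corresponding root lines.

Let $P$ be the tangent space of $\nu^{-1}C$ at $1$. It contains $(\mathrm{Ad}\,\nu^{-1}-1)\mathfrak h$. It also contains $\mathfrak t$, since $s\mapsto\nu^{-1}s\nu s^{-1}$ maps $T$ onto $T$.

As $\nu$ permutes the root lines of $\mathfrak h_O$ cyclically, $(\mathrm{Ad}\,\nu^{-1}-1)\mathfrak h_O$ has codimension at most one in $\mathfrak h_O$. But $\dim P=\dim C\le d-r$. Hence $\dim C=d-r$ and
$$P=\mathfrak t\oplus\bigoplus_O\ker\varphi_O,$$
where $\varphi_O$ is a nonzero $\nu$-invariant linear form on $\mathfrak h_O$. By invariance, $\varphi_O$ is nonzero on every root line of $\mathfrak h_O$.

The closure of $C$ is a component of a fibre of $\chi$. Any other component is invariant under conjugation, and so misses $C$. Thus $C$ is open in that fibre.

By linear independence of characters, choose $s_1,\dots,s_h\in T$ so that, for each $O$, the matrix $(\gamma(s_i)^{-1})_{i\le h,\,\gamma\in O}$ is invertible. The forms $\varphi_O\circ\mathrm{Ad}\,s_i^{-1}$ are then a basis of $\mathfrak h_O^*$. Therefore
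$$\bigcap_i\mathrm{Ad}(s_i)P=\mathfrak t.$$
Write $s_i\nu s_i^{-1}=t_i\nu$ with $t_i\in T$. The tangent space at $1$ of $(t_i\nu)^{-1}C=s_i(\nu^{-1}C)s_i^{-1}$ is $\mathrm{Ad}(s_i)P$. So $\bigcap_it_i^{-1}C$ has dimension at most $r$ at $\nu$.

It follows that the morphism
$$T^h\times H\to T^h\times(H/\!/H)^h,\qquad(t,b)\mapsto(t,(\chi(t_ib))_i)$$
has a fibre of local dimension at most $r=d-hr$ at some point. By the fibre dimension theorem it is dominant, which proves the proposition. ∎

From now on assume that $H\le GL_n(k)$ is irreducible and satisfies $(*)$. Take $T$ as in Corollary 3.2, and put
$$I=\{1,\dots,h-1\},\qquad J=\{h,\dots,2h-2\}.$$
The linear span of $T$ in $M_n(k)$ has dimension at most $n\le2h-2$. Since $G\cap T$ is dense in $T$, we can choose $t_0,\dots,t_{2h-2}\in G\cap T$ with two properties:

* $t_0=\sum_{i\in I\cup J}\lambda_it_i$ for some $\lambda_i\in k$;
* the map $b\mapsto(\chi(t_ib))_{i\in S}$ is dominant for $S=\{0\}\cup I$ and for $S=\{0\}\cup J$.

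For every $b\in H$ we then have $x+y=z$, where
$$x=\mathrm{tr}(t_0b),\qquad y=-\sum_{i\in I}\lambda_i\,\mathrm{tr}(t_ib),\qquad z=\sum_{i\in J}\lambda_i\,\mathrm{tr}(t_ib).\tag{1}$$

**Lemma 4.2.** *Let $b$ realize the generic type over $G$, and let $c_i$ be the conjugacy class of $t_ib$, regarded as an imaginary. For $S=\{0\}\cup I$ and for $S=\{0\}\cup J$, the elements $(c_i)_{i\in S}$ are independent over $G$.*

*Proof.* For $g\in G$, consider the definable set
$$\{g'\in G: t_ig'\text{ is $G$-conjugate to }t_ig\text{ for all }i\in S\}.$$
By dominance, for $g$ in a dense open set it lies in a variety of dimension $d-hr=r$. It then has rank at most $\alpha r$. By definability of rank the same bound holds for $b$, so $\mathrm{rk}(b/c_S)\le\alpha r$. Thus $\mathrm{rk}(c_S)\ge h\alpha r$. Each of the $h$ elements $c_i$ has rank at most $\alpha r$, so they are independent. ∎

We record a consequence of Burnside's theorem. The group $G$ spans $M_n(k)$. The differences $g-g'$ span a nonzero two-sided ideal, so they span $M_n(k)$ too. Fix a basis $b_1,\dots,b_{n^2}$ of $M_n(k)$ contained in $G$.

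## 5. Interpreting the field

**Theorem 5.1.** *After conjugation in $GL_n(k)$, the ring generated by $G$ is $M_n(F)$ for an algebraically closed subfield $F\le k$. The field $F$ and the inclusion $G\to GL_n(F)$ are definable in $G$.*

Let $M$ be the structure $G$ with its imaginary sorts, and let $\mathbb M$ be a monster model. In this section all formulas, types, closures and automorphisms are over $M$.

### Germs

The trace is defined only on $M$, and is not yet known to be definable. We handle it through germs.

Consider pairs $(f,a)$, where $a$ is a finite tuple from $\mathbb M$ and $f$ is an *arbitrary* $k$-valued function on the $M$-points of the sort of $a$. Identify $(f,a)$ with $(f',a')$ if $\mathrm{tp}(a,a')$ contains a formula all of whose solutions $(a_0,a_0')$ in $M$ satisfy $f(a_0)=f'(a'_0)$. This is an equivalence relation because $M\prec\mathbb M$.

Call the class of $(f,a)$ a *germ*, and write it $f[a]$. Germs form a $k$-vector space under pointwise operations. Automorphisms act linearly on it by $\sigma(f[a])=f[\sigma a]$.

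**Lemma 5.2.** *Every germ $\xi$ can be written as $f[e]$ in such a way that:*

1. *if $e'\equiv e$ and $f[e']=f[e]$, then $e'\in\mathrm{acl}(e)$;*
2. *if $\mathrm{Aut}(\mathbb M/E)$ fixes $\xi$, then $e\in\mathrm{acl}(E)$.*

*Proof.* Write $\xi=f_0[a]$. Call $a'$ a *presentation* if $a'\equiv a$ and $f_0[a']=\xi$. Choose a presentation $a'$ with $\rho=\mathrm{rk}(a'/a)$ maximal. All presentations are conjugate under automorphisms fixing $\xi$, so any presentation has rank at most $\rho$ over any other.

Let $q$ be the global nonforking extension of $\mathrm{stp}(a'/a)$. Let $e\in\mathrm{acl}(a)$ be its canonical base, which is a single imaginary by total transcendence.

If $\sigma$ fixes $e$, then it fixes $q$. A realization $a''$ of $q|(a,\sigma a)$ then gives $\xi=f_0[a'']=\sigma\xi$. By compactness there is a formula $\theta\in\mathrm{tp}(a,e)$ such that $f_0$ is constant on $\theta(M,e_0)$ for each $e_0\in M$. Let $f(e_0)$ be this constant, or $0$ if the set is empty. Then $\xi=f[e]$.

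Now let $\sigma$ fix $\xi$. Take $a_1\models q|(a,\sigma a)$ and $a_2\models\sigma q|(a,\sigma a,a_1)$. Both are presentations, so $\mathrm{rk}(a_2/a_1)\le\rho=\mathrm{rk}(\sigma q)$. Hence $\sigma q$ does not fork over $a_1$, and $\sigma e\in\mathrm{acl}(a_1)$. Since $a_1$ is independent of $\sigma e$ over $e$, we get $\sigma e\in\mathrm{acl}(e)$. This proves (1). Under the hypothesis of (2), it shows that $e$ has boundedly many conjugates over $E$, so $e\in\mathrm{acl}(E)$. ∎

Take $b$ and $c_i$ as in Lemma 4.2, and regard $x,y,z$ in (1) as germs. They are germs of functions of $c_0$, $c_I$ and $c_J$ respectively. Write $y=f[e_y]$ and $z=f'[e_z]$ as in Lemma 5.2.

Then $e_y\in\mathrm{acl}(c_I)$ and $e_z\in\mathrm{acl}(c_J)$, so each is independent of $c_0$. Since $x+y=z$, they are interalgebraic over $c_0$. In particular they have equal rank. Put $p=\mathrm{tp}(e_y)$.

**Lemma 5.3.** *Let $g,g'\in\mathrm{dcl}(E)$ each be generic over $M$, and let $e\models p|E$. There is $e'\models p|E$, interalgebraic with $e$ over $E$, such that*
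$$f[e']=f[e]+\mathrm{tr}[g]-\mathrm{tr}[g'].$$

*Proof.* Let $c,c'$ be the classes of $g,g'$. By stationarity $(c,e)\equiv(c_0,e_y)$. So there is $e^*\equiv e_z$, interalgebraic with $e$ over $c$, with $f'[e^*]=f[e]+\mathrm{tr}[g]$. Comparing ranks shows that $e^*$ is independent of $E$. Hence $(c',e^*)\equiv(c_0,e_z)$, and the same argument in reverse produces $e'$. ∎

### Proof of Theorem 5.1

For $w=(w_1,w_1',\dots,w_m,w_m')\in G^{2m}$, put
$$u(w)=\sum_i(w_i-w_i')\in M_n(k),\qquad s(g,w)=\mathrm{tr}(g\,u(w)).$$
Let $R_m=u(G^{2m})$ and $R=\bigcup_mR_m$. Then $R$ is a ring, possibly without identity, which spans $M_n(k)$.

Call a triple $(w,g,e)$ from $\mathbb M$ *general* if $g$ is generic over $w$ and $e\models p|(w,g)$. No condition is placed on $w$. For such a triple each $gw_i$ and $gw_i'$ is generic over $M$. Applying Lemma 5.3 $m$ times gives $e'\models p$, interalgebraic with $e$ over $(w,g)$, with
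$$f[e']=f[e]+s[g,w].\tag{2}$$

**Step 1: the condition $u(w)=0$ is definable.** Fix $\varphi\in p$ of rank $\mathrm{rk}\,p$ and degree one. The general triples form a type-definable set. By (2) and compactness, there is a formula $\theta(w,g,e,e')$ such that:

* (a) every general triple satisfies $\exists e'\,\theta$;
* (b) every solution of $\theta$ in $M$ satisfies $f(e')=f(e)+s(g,w)$;
* (c) $\theta$ implies $\varphi(e')$, and has finitely many solutions $e$ for each $(w,g,e')$.

Indeed, each general triple satisfies $\exists e'\,\theta$ for some $\theta$ with (b) and (c), and these two properties are preserved by finite disjunctions. By (c) and ranks, every witness $e'$ for a general triple realizes $p$.

We claim that, for $w\in G^{2m}$, we have $u(w)=0$ if and only if
$$Z_w=\{(g,g'):\exists e\,\exists e'\ \theta(w,g,e,e')\wedge\theta(w,g',e,e')\}$$
is generic in $G^2$. The latter is a definable condition on $w$.

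Suppose $Z_w$ is generic. It is then dense in $H^2$, so (b) gives $\mathrm{tr}((g-g')u(w))=0$ for all $g,g'\in H$. Hence $u(w)=0$.

Conversely, suppose $u(w)=0$. Take independent $g,g',e$, with $g,g'$ generic and $e\models p$. Choose $e'$ with $\theta(w,g,e,e')$. As $w$ lies in $M$, (b) gives $f[e']=f[e]$. So $e'\in\mathrm{acl}(e)$ by Lemma 5.2(1). The elements $g,g'$ have the same type over $\mathrm{acl}(e)$, so $\theta(w,g',e,e')$ holds too. Thus $Z_w$ is generic.

It follows that each $R_m$ is definable, as a quotient of $G^{2m}$. The inclusions, the ring operations between these sets, and left and right multiplication by $G$ are definable.

**Step 2: $\mathrm{rk}\,R_m$ is bounded independently of $m$.** Let $w$ be a $2m$-tuple from $\mathbb M$, and take $g$ generic over $w$. By (2), for each $l\le n^2$ there are $e_l,e_l'\models p$ with
$$s[b_lg,w]=f[e_l']-f[e_l].$$
Let $\sigma$ fix $g$ and all $e_l,e'_l$. Then $s[b_lg,w]=s[b_lg,\sigma w]$ for all $l$.

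In $M$, the equations $s(b_lg,w)=s(b_lg,w')$ for all $l$ imply $u(w)=u(w')$. So some formula in $\mathrm{tp}(g,w,\sigma w)$ implies the definable relation $u(w)=u(w')$ in $M$, and hence in $\mathbb M$. The element of $R_m$ represented by $w$ is therefore definable over $g$ and the $e_l,e_l'$. This gives
$$\mathrm{rk}\,R_m\le\mathrm{rk}\,G+2n^2\,\mathrm{rk}\,p.$$

**Step 3: $R$ is definable.** Here a definable subset of $R$ means a definable subset of some $R_m$. By Step 2 there is one, $X$, of maximal rank and degree one. The set
$$S=\{a\in R:\mathrm{rk}(X\cap(X+a))=\mathrm{rk}\,X\}\subseteq X-X$$
is a definable additive subgroup. The translates $X+g-1$, for $g\in G$, lie in a single definable set of rank $\mathrm{rk}\,X$. That set has finite degree, so $G-1$ meets only finitely many cosets of $S$.

Definable subgroups of $R$ with this last property are closed under finite intersections, and under left and right multiplication by elements of $G$. So there is a smallest one, $S_0$, and it is invariant under these multiplications. Then $\{g\in G:g-1\in S_0\}$ is a definable subgroup of finite index in $G$, and thus equals $G$. Hence $R=S_0$.

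**Step 4: the structure of $R$.** As $R$ spans $M_n(k)$, we have $aRa'\ne0$ for all nonzero matrices $a,a'$. Let $L$ be a minimal nonzero definable left ideal of $R$. Then $Ra=L$ for each nonzero $a\in L$, so $L$ is a faithful simple $R$-module. Also $R$ satisfies the standard polynomial identity of degree $2n$.

Kaplansky's theorem [Ka] says that a primitive ring with such an identity is a simple unital algebra, finite-dimensional over its centre. The identity of $R$ is the identity matrix, so $R$ is the ring generated by $G$. The centre $F=R\cap k$ is an infinite definable field, hence algebraically closed. So $R$ is a full matrix algebra over $F$.

The surjection $R\otimes_Fk\to M_n(k)$ is an isomorphism, since its source is simple. By Skolem–Noether, $R$ is conjugate to $M_n(F)$. The coordinate maps $R\to F$ are definable using the matrix units as parameters. ∎

## 6. Definable subgroups in characteristic zero

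**Theorem 6.1.** *Let $K$ be a field of finite Morley rank and characteristic zero. Let $H\le GL_n(K)$ satisfy the hypotheses of Theorem A. Then $H(K)$ has no proper dense definable subgroup.*

Let $G$ be a dense definable subgroup. We may assume that $G$ is connected. We work in a monster model, over a sufficiently saturated model $M$ containing all parameters, including the $t_i,\lambda_i,b_l$ of §4.

As in [BMW1], we compare the full structure with its reduct to the pure field. Write $\mathrm{td}$, $\mathrm{acl}_0$ and "$0$-independent" for transcendence degree, algebraic closure and independence in the pure field over $M$. Points of algebraic varieties are regarded as tuples from $K$. Our aim is to prove $\alpha\ge\mathrm{rk}\,K$.

### Coherent hulls

Call a finite tuple $a$ from $K$ *tame* if $\mathrm{rk}(a/E)\le\alpha\,\mathrm{td}(a/E)$ for every small $E\subseteq K$. Call it *coherent* if it is tame and $\mathrm{rk}(a)=\alpha\,\mathrm{td}(a)$. The latter notion is modelled on the one used for pseudofinite dimension in [BaB].

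Both properties are invariant under automorphisms and depend only on $\mathrm{acl}_0(a)$. Concatenations of tame tuples are tame, by additivity. Elements of $G$ are tame by Proposition 3.1, and generic elements of $G$ are coherent.

**Lemma 6.2.** *Let $a,a'$ be coherent.*

1. *For $c\in\mathrm{acl}_0(a)$, the following are equivalent: $c$ is tame; $c$ is coherent; $\mathrm{rk}(a/c)=\alpha\,\mathrm{td}(a/c)$.*
2. *Suppose $c\in\mathrm{acl}_0(a)\cap\mathrm{acl}_0(a')$ is coherent and $a,a'$ are independent over $c$. Then $aa'$ is coherent, and $a,a'$ are $0$-independent over $c$.*
3. *If $aa'$ is coherent, then so is the pure-field canonical base $e$ of $a'$ over $\mathrm{acl}_0(a)$.*

*Proof.* (1) We have
$$\mathrm{rk}(c)+\mathrm{rk}(a/c)=\alpha\,\mathrm{td}(c)+\alpha\,\mathrm{td}(a/c).$$
If $c$ is tame, the corresponding terms must be equal, which gives the other two conditions. Conversely, assume $\mathrm{rk}(a/c)=\alpha\,\mathrm{td}(a/c)$. Given $E$, move $a$ over $c$ to make it independent of $E$ over $c$. Then
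$$\mathrm{rk}(c/E)=\mathrm{rk}(a/E)-\mathrm{rk}(a/c)\le\alpha\big(\mathrm{td}(a/E)-\mathrm{td}(a/c)\big)\le\alpha\,\mathrm{td}(c/E).$$

(2) Both assertions follow from
$$\mathrm{rk}(aa')=\alpha\big(\mathrm{td}(a)+\mathrm{td}(a')-\mathrm{td}(c)\big)\ge\alpha\,\mathrm{td}(aa')\ge\mathrm{rk}(aa').$$

(3) Let $\bar a$ be a long finite Morley sequence in $\mathrm{stp}(a'/a)$. By (2), $a\bar a$ is coherent and $\bar a$ is also a pure-field Morley sequence over $\mathrm{acl}_0(a)$. Hence $e\in\mathrm{acl}_0(\bar a)$. By (1), $\bar a$ is coherent. Moreover
$$\mathrm{rk}(\bar a/e)\ge\mathrm{rk}(\bar a/a)=\alpha\,\mathrm{td}(\bar a/a)=\alpha\,\mathrm{td}(\bar a/e).$$
Tameness gives the reverse inequality, so $e$ is coherent by (1). ∎

**Lemma 6.3.** *Let $a$ be coherent and let $v\in\mathrm{acl}_0(a)$ be a finite tuple. Among the fields $\mathrm{acl}_0(c)\subseteq\mathrm{acl}_0(a)$ that contain $v$ and have $c$ coherent, there is a smallest one.*

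*Proof.* Choose $a'\equiv_va$ such that $aa'$ is coherent and $\rho=\mathrm{td}(a'/a)$ is maximal; the choice $a'=a$ is allowed. Let $e$ be as in Lemma 6.2(3). Then $e$ is coherent. Also $v\in\mathrm{acl}_0(e)$, because $a,a'$ are $0$-independent over $e$.

Let $c$ be any tuple as in the statement. Choose $a_1\models\mathrm{stp}(a/c)$ independent of $aa'$ over $c$. By Lemma 6.2, the tuples $aa'a_1$ and $a_1a'$ are coherent, and $a_1$ is $0$-independent of $aa'$ over $c$. As $a_1\equiv_va$, maximality gives
$$\mathrm{td}(a'/a_1)\le\rho=\mathrm{td}(a'/aa_1).$$
The locus of $a'$ over $\mathrm{acl}_0(aa_1)$ is thus defined over $\mathrm{acl}_0(a_1)$ as well as over $\mathrm{acl}_0(a)$. Hence $e\in\mathrm{acl}_0(a)\cap\mathrm{acl}_0(a_1)=\mathrm{acl}_0(c)$. ∎

Call this smallest field the *hull* $\widehat v$ of $v$, and put $D(v)=\mathrm{td}(\widehat v)$. Hulls are always taken inside a given coherent tuple. They do not change when that tuple is enlarged, and they commute with automorphisms.

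If $v'\in\mathrm{acl}_0(v)$, then $\widehat{v'}\subseteq\widehat v$. By Lemma 6.2(1), the hull of $(v,v')$ is $\mathrm{acl}_0(\widehat v,\widehat{v'})$. So $D$ is monotone and submodular.

Let $v_1,v_2,v_3$ be vectors whose hulls are $0$-independent. Then
$$D(v_1+v_2)\ge D(v_1),\tag{3}$$
$$D(v_1+v_2+v_3)+D(v_2)\le D(v_1+v_2)+D(v_2+v_3).\tag{4}$$
For (3), use $D(v_1+v_2)+D(v_2)\ge D(v_1,v_2)$. Inequality (4) is an analogue of the Kaimanovich–Vershik entropy inequality [KV]. To prove it, apply submodularity to $(v_1+v_2,v_3)$ and $(v_1,v_2+v_3)$. Each pair determines the total sum, and together they determine $(v_1,v_2,v_3)$.

**Lemma 6.4.** *For independent generic $g_1,\dots,g_m\in G$, the number $D(g_1+\dots+g_m)$, computed inside $(g_1,\dots,g_m)$, is bounded independently of $m$.*

*Proof.* Let $b\in G$ be generic, so that $\mathrm{td}(b)=d$. Put $\chi_i=\chi(t_ib)$. Corollary 3.2 gives $\mathrm{rk}(\chi_i)\le\alpha r$. Hence $\mathrm{rk}(b/\chi_i)\ge\alpha(d-r)=\alpha\,\mathrm{td}(b/\chi_i)$, and $\chi_i$ is coherent by Lemma 6.2(1).

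By the choice of the $t_i$, the tuple $\chi_0$ is $0$-independent of $\chi_I$, and also of $\chi_J$. By coherence the same holds for independence in the full structure. The hulls of the elements $x,y,z$ of (1) lie in $\mathrm{acl}_0(\chi_0)$, $\mathrm{acl}_0(\chi_I)$ and $\mathrm{acl}_0(\chi_J)$ respectively. Thus
$$D(x)+D(y)=D(x,y)=D(x,z)=D(x)+D(z),$$
and so $D(x+y)=D(y)$.

Take $m$ independent realizations of $\mathrm{stp}(b/\chi_I)$. Together they form a coherent tuple. Let $\chi_0^j$ and $x_j$ be the corresponding copies of $\chi_0$ and $x$. The tuples $\chi_I,\chi_0^1,\dots,\chi_0^m$ are independent in both senses, and $D(x_j+y)=D(y)$ for each $j$. Induction using (4), with $v_2=y$, gives $D(y+\sum_jx_j)\le D(y)$. Hence $D(\sum_jx_j)\le2D(y)$.

The coherent tuple $(\chi_0^j)_j$ has the same type as $(\chi(b_lg_j))_j$, for each basis element $b_l$. Therefore $D(\mathrm{tr}(b_l\sum_jg_j))\le2D(y)$. These $n^2$ traces determine $\sum_jg_j$ linearly, so $D(\sum_jg_j)\le2n^2D(y)$. ∎

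### Proof of Theorem 6.1

**Step 1: an abelian group.** By (3) and Lemma 6.4, $D(g_1+\dots+g_m)$ takes a constant value $D_\infty>0$ for all large $m$. Fix such an $m$. Take $3m$ independent generics of $G$, split into blocks $\bar g_1,\bar g_2,\bar g_3$ of length $m$, with sums $u_1,u_2,u_3$.

Each of the seven nonempty subsums of $u_1,u_2,u_3$ has a hull of transcendence degree $D_\infty$. Consider three distinct subsums. If they have the form $v,v',v+v'$, then each of their hulls is algebraic over the other two. Otherwise they span the same $\mathbb Q$-space as $u_1,u_2,u_3$. Their hulls then generate a field of transcendence degree $3D_\infty$, so are $0$-independent.

The seven hulls therefore form an abelian group configuration in the pure field. Hrushovski's abelian group configuration theorem ([BHM, Theorem C.2]; [BaB, Theorem 3.3]) gives a connected commutative algebraic group $A$ over $M$, and points $a_1,a_2\in A$, such that
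$$\mathrm{acl}_0(a_1)=\widehat{u_1},\qquad\mathrm{acl}_0(a_2)=\widehat{u_2},\qquad\mathrm{acl}_0(a_1+a_2)=\widehat{u_1+u_2}.$$
Replace $A$ by $A\times(M_n,+)$ and $a_i$ by $(a_i,u_i)$. These equalities persist, and we now have a homomorphism $\pi:A\to M_n$ over $M$ with $\pi(a_i)=u_i$.

The points $a_1,a_2,a_1+a_2$ are pairwise $0$-independent. By coherence they are pairwise independent in the full structure. By Fact 1, $\mathrm{tp}(a_1)$ is the generic type of an $M$-definable coset of a connected definable subgroup $B\le A(K)$.

Let $U$ be the largest vector subgroup of $A$, so that $A/U$ is semiabelian.

**Step 2: $B\cap U\ne0$.** Let $g\in G$ be generic over everything chosen so far. Some automorphism over $M$ sends $(\bar g_1,\bar g_2)$ to $(g\bar g_1,g\bar g_2)$. Let $a_i'$ be the image of $a_i$, so that $\pi(a_i')=gu_i$.

Work inside the coherent tuple $(g,\bar g_1,\bar g_2)$. For any matrix $v$ in its field-theoretic algebraic closure, $(g,v)$ and $(g,gv)$ have the same hull. Hence, in the pure field over $g$, the points $a_1',a_2',a_1'+a_2'$ are interalgebraic with $a_1,a_2,a_1+a_2$ respectively.

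Apply Fact 1 in the pure field to $(a_1,a_1')$ and $(a_2,a_2')$. The locus of $(a_1,a_1')$ over $\mathrm{acl}_0(g)$ is a coset of a connected algebraic subgroup $\Lambda\le A\times A$. The first projection has finite kernel on $\Lambda$.

Let $\Lambda'$ be the image of $\Lambda$ in $(A/U)^2$. The identity component of $\Lambda\cap(U\times A)$ maps to $U$ with finite kernel. It is therefore unipotent, and lies in $U\times U$. So the first projection also has finite kernel on $\Lambda'$. By rigidity of algebraic subgroups of semiabelian varieties, $\Lambda'$ is defined over $M$.

Let $(\tilde a,\tilde a')$ be an independent copy of $(a_1,a_1')$ over $\mathrm{acl}(g)$, in the full structure. Then $g,a_1,\tilde a$ are independent, and $(a_1-\tilde a,\,a_1'-\tilde a')\in\Lambda$. So the image of $a_1'-\tilde a'$ in $A/U$ is algebraic over $(a_1,\tilde a)$. Both $a_1'$ and $\tilde a'$ realize $\mathrm{tp}(a_1)$, so $a_1'-\tilde a'\in B$.

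Suppose $B\cap U=0$. Then $B$ embeds definably in $A/U$, so $a_1'-\tilde a'\in\mathrm{acl}(a_1,\tilde a)$. Applying $\pi$ gives
$$gv\in\mathrm{acl}(a_1,\tilde a),\qquad\text{where }v=\pi(a_1-\tilde a).$$
Here $v\ne0$, since it is the difference of two independent realizations of the nonalgebraic type $\mathrm{tp}(u_1)$. But $g$ is generic in $G$, hence Zariski generic in $H$, over $\mathrm{acl}(a_1,\tilde a)$. So the map $g\mapsto gv$ is constant on $H$. Thus $H$ fixes the columns of $v$, contradicting irreducibility.

**Step 3: conclusion.** As the characteristic is zero, the nonzero definable subgroup $B\cap U$ is a vector subspace of $U$. It contains a line defined over $M$. Let $\ell$ be a generic point of that line over $a_1$. Then $a_1+\ell$ realizes $\mathrm{tp}(a_1)$, so it is tame. Therefore
$$\mathrm{rk}\,K=\mathrm{rk}(a_1+\ell/a_1)\le\alpha\,\mathrm{td}(a_1+\ell/a_1)=\alpha.$$
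Hence $\mathrm{rk}\,G\ge d\cdot\mathrm{rk}\,K=\mathrm{rk}\,H(K)$. Since $H(K)$ has no proper subgroup of finite index, $G=H(K)$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem A.** First suppose that $G$ is connected. By Theorem 5.1 we may assume that $G$ generates the ring $M_n(F)$, and is a definable subgroup of $GL_n(F)$, where $F$ with its induced structure has finite Morley rank. Its closure $H$ is defined over $F$. In characteristic zero, Theorem 6.1 gives $G=H(F)$.

In positive characteristic, let $N$ be a minimal dense definable subgroup of the image of $G$ in the adjoint group $H_{\rm ad}(F)$. Every nontrivial normal subgroup of $N$ is dense. So $N$ is definably simple, and hence simple. By Poizat's theorem [Po2, Théorème 1], quoted in §1, $N\cong H_1(F_1)$ for an adjoint simple algebraic group $H_1$ over an algebraically closed field $F_1$.

By the Borel–Tits theorem [BT], a homomorphism $H_1(F_1)\to H_{\rm ad}(F)$ with dense image is induced by a field embedding $F_1\to F$, followed by an isogeny. Regard $F_1$ as a subfield of $F$. As $H_1$ is adjoint, the isogeny is bijective on $F$-points. So $H_1(F_1)$ is a definable subgroup of $H_1(F)$. A nonconstant matrix coordinate maps it onto a cofinite subset of $F_1$. Thus $F_1$ is definable, and $F_1=F$. It follows that $G$ maps onto $H_{\rm ad}(F)$, so it has finite index in $H(F)$ and equals it.

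For general $G$, apply this to the connected component $G^\circ$, which is still dense. Each $g\in G$ normalizes the ring $M_n(F)$ generated by $G^\circ$. By Skolem–Noether, $g=\lambda g_0$ with $\lambda\in k$ and $g_0\in GL_n(F)$. Since $\det g=1$, the scalar $\lambda$ is algebraic over $F$, so lies in $F$. Hence $g\in H(F)=G^\circ$. ∎

**Proof of Theorem B.** We use two observations.

(i) An adjoint simple group $H_1$ of classical type or type $G_2$ has no proper dense definable subgroup. Indeed, $H_1$ is a central quotient of one of the groups listed after Theorem A, and Theorem 6.1 applies to preimages.

(ii) A definable subgroup of a linear algebraic group that contains a unipotent element $u\ne1$ contains the closed group $\exp(K\log u)$. This holds because $K^+$ has no proper nonzero definable subgroup.

*Part 1.* The group $\overline G$ is connected and not solvable. Let $H_1$ be any adjoint simple quotient of it. Then $G$ embeds in $H_1(K)$ with dense image.

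Suppose $H_1$ is classical or of type $G_2$. By (i), the embedding is onto. The preimage in $G$ of a Borel subgroup is then a connected, definable, solvable, nonabelian group. By the Lie–Kolchin theorem it contains a nontrivial unipotent element. By (ii) and simplicity, $G$ is generated by connected closed subgroups. So $G$ is closed, a contradiction.

Thus $H_1$ has type $F_4,E_6,E_7$ or $E_8$. By the Levi decomposition, $\overline G$ contains a subgroup of that type, which forces $n\ge26$. By Corollary 3.2, $\mathrm{rk}\,G$ is divisible by $h+1$, which is $13,13,19$ or $31$ respectively.

*Part 2.* Let $N$ be the largest connected closed subgroup contained in $G$. It is normalized by $G$, hence by $\overline G$. By (ii), the subgroup $G/N$ of the linear algebraic group $\overline G/N$ has no nontrivial unipotent element.

Suppose $G/N$ is nonabelian, and choose a minimal connected definable nonabelian subgroup $P$ of it. Its Zariski closure is connected. It is not solvable, since otherwise the commutators of $P$ would be unipotent. So it has an adjoint simple quotient $H_1$, which is classical or of type $G_2$ because $n\le25$.

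By (i), $P$ maps onto $H_1(K)$. The connected component of the preimage in $P$ of a Borel subgroup is then a proper connected definable nonabelian subgroup of $P$. This contradicts minimality.

Hence $G/N$ is abelian, and so is its closure $\overline G/N$. Therefore $[\overline G,\overline G]\le N\le G$. ∎
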